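\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\Mfd}{\mathrm{Mfd}}
\newcommand{\MT}{\mathrm{MT}\theta}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\BDiff}{BDiff}
\DeclareMathOperator{\BhAut}{BhAut}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\CE}{CE}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
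\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{Conjecture}{Conjecture}[section]

\title[Stable Homology of Moduli Spaces of Manifolds]{The Stable Homology of Moduli Spaces of Odd and Even Dimensional Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact manifold of dimension $p+q$, where $3\le p\le q$. We prove that the moduli space of $M$, stabilized by connected sum with $S^p\times S^q$, has the integral homology of a homotopy pullback formed from a Madsen--Tillmann space and spaces of homotopy automorphisms. There is no restriction on the degree, the fundamental group, or the parity of the dimension. As an application we show that the stable homology for $\#^g(S^p\times S^q)$ contains the homology of a truncated Lie graph complex, and for large $q$ the unstable cohomology of $\Out(F_r)$.
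\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Write $W^{p,q}_{g,1}$ for $\#^g(S^p\times S^q)$ with an open disk removed. Galatius and Randal-Williams showed that for $n\geq 3$ the homology of $\BDiff_\partial(W^{n,n}_{g,1})$ stabilizes with $g$, and that the limit is the homology of the infinite loop space of a Thom spectrum \cite{GRW14,GRW18,GRW17}. Perlmutter proved stability for $W^{n,n+1}_{g,1}$ with $n\geq4$ \cite{Pe13}, and later for other products of spheres \cite{Pe14}. His theorems leave open the problem of describing the limit.

In odd dimensions the Thom spectrum gives the wrong answer, by a vanishing theorem of Ebert \cite{Eb}. Hebestreit and Perlmutter \cite{HP} relate a larger stable moduli space to a cobordism category whose homotopy type they do not determine. Ebert and Reinhold \cite{ER} compute the rational stable cohomology for $W^{n,n+1}_{g,1}$ in degrees at most $n-3$. They compare diffeomorphisms with homotopy automorphisms by surgery and pseudoisotopy theory \cite{WW}, a method confined to the concordance stable range. Formulas in all degrees are known for odd dimensional manifolds whose boundary is allowed to move \cite{BP,LF}.

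In this paper we show that after stabilization the comparison with homotopy automorphisms can be made in all degrees. Fix $3\le p\le q$ and put $d=p+q$. Let $\xi\colon B\to BO$ be a fibration with $B$ path connected. A \emph{$\xi$-structure} on a manifold is a lift of its stable tangent bundle to $B$. Let $\MT$ be the Thom spectrum of the inverse of the canonical $d$-plane bundle over $B\times_{BO}BO(d)$.

Let $M$ be a compact $d$-dimensional $\xi$-manifold with nonempty boundary. Denote by $\cM(M)$ the moduli space of $\xi$-manifolds diffeomorphic to $M$ relative to the boundary. Denote by $\cH(M)$ the classifying space of \emph{normal homotopy automorphisms} of $M$. Such an automorphism is a self-equivalence of $M$ over $B$, fixed on $\partial M$, together with a homotopy between the Pontryagin--Thom collapse map of $M$ and its image. We set
$$\cM_\infty(M)=\colim_g\cM\big(M\#g(S^p\times S^q)\big),\qquad \cH_\infty(M)=\colim_g\cH\big(M\#g(S^p\times S^q)\big).$$

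The morphism spaces of the cobordism category $\cC$ of $\xi$-manifolds are unions of spaces $\cM(W)$, and $\Omega B\cC\simeq\Omega^\infty\MT$ by \cite{GMTW}. Using the spaces $\cH(W)$ in their place gives a category $\cC^h$, which we define in Section \ref{sec:hcob}. There results a commutative square
\begin{equation}\label{eq:square}
\vcenter{\xymatrix{\cM_\infty(M)\ar[r]\ar[d]&\Omega^\infty\MT\ar[d]\\ \cH_\infty(M)\ar[r]&\Omega B\cC^h.}}
\end{equation}

\begin{theorem}\label{thm:main}
Suppose that $3\le p\le q$ and that $M\to B$ is $p$-connected. Then the map to the homotopy pullback
$$\cM_\infty(M)\longrightarrow \cH_\infty(M)\times_{\Omega B\cC^h}\Omega^\infty\MT$$
is an integral homology isomorphism onto the path component that it hits.
\end{theorem}

No diffeomorphism group appears on the right hand side. Smooth manifolds enter only through the sets that index the objects of $\cC^h$ and the components of its morphism spaces.

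Every connected $M$ satisfies the hypothesis when $B$ is the $p$-th Moore--Postnikov stage of $M\to BO$. If in addition $(M,\partial M)$ is $(p-1)$-connected, then the space of $\xi$-structures relative to $\partial M$ is contractible, so $\cM(M)=\BDiff_\partial(M)$. With \cite[Theorem 1.1]{Pe13} we obtain the following.

\begin{corollary}
Let $n\ge4$, $(p,q)=(n,n+1)$, and let $B$ be the $n$-connected cover of $BO$. For $2k\le g-3$, the group $H_k(\BDiff_\partial(W^{n,n+1}_{g,1});\Z)$ is the $k$-th homology of a component of $\cH_\infty(D^{2n+1})\times_{\Omega B\cC^h}\Omega^\infty\MT$.
\end{corollary}

\begin{corollary}\label{cor:invariance}
Under the hypotheses of Theorem \ref{thm:main}, the homology of $\cM_\infty(M)$ depends only on the normal homotopy type of $M$ relative to its boundary. In particular, it is unchanged by $h$-cobordisms relative to the boundary and by the action of $L_{d+1}(\Z[\pi_1M])$.
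\end{corollary}

Theorem \ref{thm:main} lets one construct smooth bundles by calculating with homotopy automorphisms. Let $\fG_D$ be Kontsevich's Lie graph complex \cite{Ko}, in the following conventions. It is spanned over $\Q$ by connected graphs with all valences at least $3$, whose vertices are labelled by the cyclic Lie operad. Vertices have degree $3-D$, edges have degree $D-2$, and reversing an edge gives the sign $(-1)^{D-1}$. The differential collapses edges that are not loops. By \cite{Ko,LV}, the part spanned by graphs of rank $r$ has homology $H^j(\Out(F_r);\det^{\otimes D})$ in degree $D(r-1)-j$. Let $\fG_D^{\le m}$ be the quotient by the graphs having a vertex of valence greater than $m$.

\begin{theorem}\label{thm:graphs}
Let $3\le p<q$, and let $m$ be the largest integer with $m(p-1)<d-2$. For every $k>0$ the image of
$$\colim_gH_k(\BDiff_\partial(W^{p,q}_{g,1});\Q)\longrightarrow \colim_gH_k(\BhAut_\partial(W^{p,q}_{g,1});\Q)$$
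contains a space of primitive classes of dimension $\dim H_k(\fG^{\le m}_{d+1})$.
\end{theorem}

If $2p\le q\le3p-2$, for instance for $S^3\times S^6$, then $m=3$ and $\fG^{\le m}_{d+1}$ has zero differential. Each connected trivalent graph of rank $r$ without symmetries then contributes a class in degree $(d+1)(r-1)$. The number of such graphs grows faster than exponentially \cite{Bol}, while the number of Miller--Morita--Mumford classes grows polynomially.

If $2r(p-1)<d-2$, then the truncation removes no graph of rank $r$. When $d$ is also odd, the stable homology therefore contains a copy of $H^j(\Out(F_r);\Q)$ in degree $(d+1)(r-1)-j$, for every $j$.

\subsection{Ideas behind the proof}
Let $\cS(W)$ be the space of smooth structures on the normal homotopy type of $W$. It is a functor of $W$ with respect to codimension zero embeddings. Its homotopy type is unknown even for a disk, and we never compute it. The proof rests on two other facts.

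The first (Section \ref{sec:removing}) is that removing a handlebody with handles of index at most $2$ does not change the homology of $\cM_\infty(W)$. For $p=q$ this is contained in \cite{GRW17}, and our induction on the handle index comes from there. The first step of that induction is proved in \cite{GRW17} by means of a complex of middle dimensional disks. We replace it with an alternating sum of gluing maps, which vanishes in homology. This is a geometric version of Scorichenko's cross-effect argument for general linear groups, see \cite{Dj}.

The second (Section \ref{sec:disjunction}) is that $\cS$ is a homotopy colimit of functors $\Emb(N,-)$, where $N$ is such a handlebody. We deduce this from the multiple disjunction theorems of Goodwillie \cite{Go90} and Goodwillie--Klein \cite{GK}, by splitting handles as in \cite{BLR}.

Together these facts express the stable homology with coefficients in any power of $\cS$ through a colimit over the category of \emph{all} manifolds. This is analogous to the theorem of Djament and Vespa \cite{DV} on twisted homology of classical groups. In Section \ref{sec:resolution} we apply it to the \v{C}ech nerve of $\cM\to\cH$, and the colimits assemble into the fibre of $B\cC\to B\cC^h$. A cobordism category of Poincar\'e complexes without normal data is studied by Picot in dimension two \cite{Pi}.

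Theorem \ref{thm:graphs} is proved in Section \ref{sec:graphs}. The graph complexes used there are those of Berglund--Madsen \cite{BM} for $p=q$ and of Stoll \cite{St} for $q\le2p-2$. In those cases $m\le2$ and the classes of Theorem \ref{thm:graphs} are absent.

\subsection{A Conjecture}
Theorem \ref{thm:main} reduces the stable homology to homotopy theory, but we do not evaluate $B\cC^h$ in closed form, and Theorem \ref{thm:graphs} is only a lower bound. Our argument also needs $p\ge3$, because the handlebodies above have $2$-handles.

\begin{Conjecture}
Theorem \ref{thm:main} holds for $p=2$ and $q\ge3$.
\end{Conjecture}

\section{Basic Definitions}

Categories are $\infty$-categories, and all limits, colimits and fibres of spaces are homotopy invariant ones. A \emph{$k$-disk} in $W$ is a neatly embedded copy of $(D^k,\partial D^k)$ in $(W,\partial W)$; a $0$-disk is an interior point. For a union of disjoint disks $Q$, we write $W\setminus Q$ for the complement of an open tubular neighborhood. We round corners, and we use collars to push codimension zero submanifolds into the interior.

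\subsection{The Moduli Spaces}
For an object $P$ of $\cC$ put $\cN(P)=\cC(\emptyset,P)$. Thus $\cM(W)$ is the component of $W$ in $\cN(\partial W)$. Let $\Mfd=\cC_{\emptyset/}$. Its objects are the compact $d$-dimensional $\xi$-manifolds. By isotopy extension, its mapping space $\Emb^\xi(N,W)$ is the fibre of the map from $\Emb(N,\operatorname{int}W)$ to the space of $\xi$-structures on $N$. Such an embedding induces a map $\cM(N)\to\cM(W)$ by gluing on the complement.

For a functor $F$ from $\Mfd$ to spaces we write
$$\Phi(F)=\colim_{\Mfd}F.$$
The colimit of a corepresentable functor is contractible, so $\Phi(\Emb^\xi(N,-))\simeq *$. A functor $Y$ on $\cC$ with a map $Y\to\cN$ determines a functor $F$ on $\Mfd$ by taking fibres, and $\colim_{\cC}Y\simeq\Phi(F)$.

We give $S^p\times S^q$ its stable framing as a hypersurface in $S^{d+1}$. This framing extends over both $D^{p+1}\times S^q$ and $S^p\times D^{q+1}$. A base point of $B$ turns stable framings into $\xi$-structures.

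\begin{defn}
A manifold $W\in\Mfd$ is \emph{admissible} if $W\to B$ is $p$-connected and a coordinate patch $D^{d-1}\subset\partial W$ with its standard structure has been chosen. The component of $\partial W$ containing this patch is the \emph{base component}.
\end{defn}

Stabilization glues on the cobordism $(\partial W\times I)\#(S^p\times S^q)$, with the connected sum formed over the patch. It preserves admissibility. All disks will be taken disjoint from the patch, so that our gluing maps commute with stabilization.

\subsection{The Homotopical Cobordism Category}\label{sec:hcob}
For a space $X$ over $B$, let $T(X)$ be the Thom spectrum of $-\xi$ over $X$, where $\xi$ is given virtual rank $d$. Let $\mathcal Z$ be the category of pairs $(X,\sigma)$ with $X$ a space over $B$ and $\sigma\in\Omega^{\infty-1}T(X)$. It has pushouts, computed on underlying spaces. Hence there is a category $\mathrm{Cospan}(\mathcal Z)$ whose morphisms are cospans, composed by pushout \cite{Ba}.

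A string of composable cobordisms is a submanifold $W\subset[a_0,a_k]\times\R^\infty$ with cuts $a_0<\dots<a_k$. Its Pontryagin--Thom collapse is a path $[a_0,a_k]\to\Omega^{\infty-1}T(W)$, whose restriction to $[a_i,a_j]$ lies in $\Omega^{\infty-1}T(W|_{[a_i,a_j]})$ for all $i\le j$. This defines a functor $\cC\to\mathrm{Cospan}(\mathcal Z)$, which is symmetric monoidal for disjoint union.

\begin{defn}
The category $\cC^h$ has the same objects as $\cC$. The space $\cC^h(P,Q)$ consists of those components of the mapping space in $\mathrm{Cospan}(\mathcal Z)$ that are hit by $\cC(P,Q)$. We put $\cN^h(P)=\cC^h(\emptyset,P)$, and let $\cH(W)$ be the component of $W$ in $\cN^h(\partial W)$. Two manifolds have the same \emph{normal homotopy type} if they lie in the same component.
\end{defn}

Explicitly, a point of $\cN^h(P)$ is a map $P\to X$ of spaces over $B$ with a nullhomotopy of the composite $S^{-1}\to T(P)\to T(X)$. This agrees with the description of $\cH(W)$ in the introduction.

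Sending a morphism to the path that it defines gives the square (\ref{eq:square}). Here the paths from $\emptyset$ to $\partial M$ are identified with loops by means of $M$. We set
$$\bK=\colim_{P\in\cC}\cN^h(P),$$
based at the image of $\colim_\cC\cN\simeq *$.

\begin{proposition}\label{prop:B}
The space $\bK$ is the fibre of $B\cC\to B\cC^h$. Consequently, the pullback in Theorem \ref{thm:main} is the fibre of the canonical map $\cH_\infty(M)\to\bK$.
\end{proposition}

\begin{proof}
By Quillen's Theorem B it suffices to show that the functor $P\mapsto\colim_{Q\in\cC}\cC^h(P,Q)$ inverts all morphisms of $\cC^h$. Every such morphism is homotopic to one from $\cC$, so we may restrict the functor to $\cC$.

Each object $P$ of $\cC$ has a dual $\overline P$, and $\cC\to\cC^h$ is monoidal. Therefore $\cC^h(P,Q)\simeq\cN^h(\overline P\sqcup Q)$, naturally in $P,Q\in\cC$. The endofunctor $\overline P\sqcup-$ of $\cC$ is right adjoint to $P\sqcup-$, and so it is cofinal. Hence
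$$\colim_{Q\in\cC}\cN^h(\overline P\sqcup Q)\longrightarrow\bK$$
is an equivalence. It is natural in $P$, and its target is constant.
\end{proof}

\subsection{Cubical Diagrams}
Put $[r]=\{1,\dots,r\}$. An \emph{$r$-cube} is a contravariant functor $S\mapsto X_S$ on the subsets of $[r]$. It is \emph{$c$-cartesian} if the map from $X_{[r]}$ to the \emph{punctured limit} $\lim_{S\ne[r]}X_S$ is $c$-connected. Its \emph{$T$-face} is its restriction to the subsets of $T$. When a cube with $r\ge1$ maps to a fixed space, it is $c$-cartesian if and only if all its cubes of fibres are.

\begin{theorem}[{Goodwillie, \cite[Theorem 2.6]{Go92}}]\label{thm:BM}
Suppose that the $T$-face of an $r$-cube is $c(|T|)$-cartesian for every $T\neq\emptyset$, where $c$ is nondecreasing. Then $\colim_{S\ne\emptyset}X_S\to X_\emptyset$ is $(r-1+\min\sum_\alpha c(|T_\alpha|))$-connected. The minimum is over the partitions $\{T_\alpha\}$ of $[r]$.
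\end{theorem}

Taking $c=0$ and letting $r$ grow gives the next statement.

\begin{corollary}\label{cor:descent}
Let $S\mapsto X_S$ be a contravariant functor on the finite sets of positive integers. If the $T$-face is $0$-cartesian for every $T\neq\emptyset$, then $\colim_{S\ne\emptyset}X_S\simeq X_\emptyset$.
\end{corollary}

We use three disjunction theorems. Parts (a) and (b) below are cases of \cite[Theorems A and B]{GK}. Part (c) is a case of \cite[Theorem D]{Go90} together with Hudson's theorem; see also \cite[Section 2]{GKK}.

\begin{theorem}[Goodwillie--Klein, Goodwillie]\label{thm:GK}
Let $W$ be a compact manifold of dimension $n\ge6$, and let $Q_1,\dots,Q_r$ be disjoint disks in $W$ of dimensions $k_j\le n-3$, with $r\geq1$. Put $Q_S=\bigcup_{j\in S}Q_j$ and $\Sigma=\sum_j(n-k_j-2)$, so that $\Sigma\ge r$.
\begin{enumerate}
\item[(a)] If $N$ is built from handles of index at most $2$, then $S\mapsto\Emb(N,W\setminus Q_S)$ is $(\Sigma-1)$-cartesian.
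\item[(b)] If $r\ge2$, then $S\mapsto\Emb_\partial(\nu Q_S,W)$ is $(3-n+\Sigma)$-cartesian. Here $\nu Q_S$ is a tubular neighborhood, and embeddings are fixed on $\nu Q_S\cap\partial W$.
\item[(c)] The spaces of concordance embeddings $\CE(Q_r,W\setminus Q_S)$, for $S\subset[r-1]$, are connected and form a $\Sigma$-cartesian $(r-1)$-cube.
\end{enumerate}
\end{theorem}

\section{Removing a Handlebody}\label{sec:removing}

Let $\mathcal U\subset\Mfd$ be the full subcategory of manifolds built from handles of index at most $2$. In this section we prove the following theorem.

\begin{theorem}\label{thm:removing}
Let $W$ be admissible and $N\in\mathcal U$. Then $\Emb^\xi(N,W)$ is nonempty and connected. For any such embedding, the map $\cM_\infty(W\setminus\operatorname{int}N)\to\cM_\infty(W)$ is a homology isomorphism.
\end{theorem}

\subsection{Cubes of Moduli Spaces}

\begin{lemma}\label{lem:cubes}
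Let $W$ be admissible and $k\le p-1$.
\begin{enumerate}
\item[(a)] Fix an embedding $\partial D^k\times D^{d-k}\to\partial W$ and a compatible $\xi$-structure on $D^k\times D^{d-k}$. The space of extensions to a $\xi$-embedding $D^k\times D^{d-k}\to W$ is nonempty and connected. The complement of such an embedding is admissible.
\item[(b)] For disjoint $k$-disks $Q_1,\dots,Q_r$ with $r\geq 1$, the cube $S\mapsto\cM_\infty(W\setminus Q_S)$ is $\lceil r/2\rceil$-cartesian.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We work relative to the attaching region. By general position and immersion theory, the derivative is a $(d-2k-1)$-connected map from embeddings of the handle to bundle maps into $TW$. Since $W\to B\times_{BO}BO(d)$ is $p$-connected, the map from these bundle maps to $\xi$-structures on the handle is $(p-k)$-connected. Both numbers are at least $1$. So the fibres of the composite are nonempty and connected. The inclusion of the complement into $W$ is $(d-k-1)$-connected, and $d-k-1\ge p$.

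(b) It is enough to treat $\cM$ in place of $\cM_\infty$, because finite limits commute with sequential colimits. The space of $\xi$-embeddings of $\nu Q_S$ relative to the boundary is connected, by (a) applied to one disk at a time. It is therefore the fibre of $\cM(W\setminus Q_S)\to\cM(W)$. This settles $r=1$.

For $r\ge2$, the spaces of $\xi$-structures on $\nu Q_S$ form a cube of products, which is cartesian. By Theorem \ref{thm:GK}(b), the cube of $\xi$-embeddings is thus $(3-d+r(q-1))$-cartesian. This number equals $(q-p+1)+(r-2)(q-1)$, which is at least $2r-3\ge\lceil r/2\rceil$.
\end{proof}

\subsection{The Trivial Disk}
We call a $k$-disk $\Delta\subset W$ \emph{trivial} if it is the standard $k$-disk in a summand $D^d$ of $W=W\natural D^d$, the sum being formed in the base component. Then
$$W\setminus\Delta\cong W\natural(S^{d-k-1}\times D^{k+1}).$$

\begin{proposition}\label{prop:trivial}
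If $W$ is admissible and $\Delta$ is a trivial $(p-1)$-disk, then $\cM_\infty(W\setminus\Delta)\to\cM_\infty(W)$ is a homology isomorphism.
\end{proposition}

\begin{proof}
Fix a degree $i$ and put $r=2i+2$. For a stably framed $(p-1)$-connected manifold $A$, attached to $W$ next to the coordinate patch, write
$$E(A)=H_i(\cM_\infty(W\natural A);\Z).$$

\emph{Step 1: A vanishing cross-effect.} Write $D^d=D^{p-1}\times D^{q+1}$. Choose points $z_0,\dots,z_r$ on distinct rays in the interior of $\frac12D^{q+1}$, and let $a_j$ be the radial arc from $z_j$ out to $\partial D^{q+1}$. Put
$$\Delta_j=D^{p-1}\times\{z_j\},\qquad D_j=D^{p-1}\times a_j,\qquad A_S=D^d\setminus(\Delta_0\cup\Delta_S)\quad\text{for }S\subset[r].$$
We attach $D^d$ to $W$ away from the $D_j$ and from $D^{p-1}\times\frac12D^{q+1}$. The manifold $A_S$ is a boundary connected sum of copies of $S^q\times D^p$, and the $D_j$ for $j\in S\cup\{0\}$ are their transverse $p$-disks.

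Filling in $\Delta_j$ gives a map $f_j\colon E(A_S)\to E(A_{S\setminus j})$. A diffeomorphism $A_{S\setminus j}\cong A_S\setminus D_j$ supported near $D_j$, followed by the inclusion, gives a map $s_j$ in the other direction. We have $f_js_j=1$, and maps with different indices commute. The maps $f_0$ and $s_0$ are defined in the same way. It suffices to show that $s_0\colon E(D^d)\to E(A_\emptyset)$ is surjective.

Consider the cube $S\mapsto\cM_\infty(W\natural A_S)$. By Lemma \ref{lem:cubes}(b) and Theorem \ref{thm:BM}, the total cofibre of its cube of singular chain complexes has no homology in degrees $\le r-1+r/2$. The total fibre is the $r$-fold desuspension of the total cofibre, so it has no homology in degrees $\le r/2-1=i$. Because of the sections $s_j$, the $i$-th homology of the total fibre is $\bigcap_{j=1}^r\ker f_j$. This subgroup of $E(A_{[r]})$ is the image of $\prod_{j=1}^r(1-s_jf_j)$. Writing $e_T=\prod_{j\in T}s_jf_j$, we obtain
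\begin{equation}\label{eq:alternating}
\sum_{T\subset[r]}(-1)^{|T|}e_T=0\qquad\text{on }E(A_{[r]}).
\end{equation}

\emph{Step 2: Two gluing maps.} The complement of $D^{p-1}\times\frac12D^{q+1}$ in $D^d$ is a copy of $A_\emptyset$ contained in $A_{[r]}$. Its inclusion induces a map $\delta\colon E(A_\emptyset)\to E(A_{[r]})$ with $f_1\cdots f_r\delta=1$. Its core sphere $y=\{0\}\times\frac34S^q$ meets each $D_j$ transversely in one point.

For $j=1,\dots,r$ attach a $p$-handle to $A_{[r]}$ along $\partial D_j$, so as to complete the $j$-th summand to a punctured $S^p\times S^q$ with its standard framing. The result is $A'=A_\emptyset\natural W^{p,q}_{r,1}$. Let $x_j$ be the $p$-sphere formed by $D_j$ and the core of the new handle. Let $\tau\colon E(A_{[r]})\to E(A')$ be induced by the inclusion. Then
$$\tau e_{[r]}\delta=\tau s_1\cdots s_r$$
is induced by $r$-fold stabilization, and so it is an isomorphism.

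\emph{Step 3: The other terms factor through $s_0$.} Let $T\neq[r]$ and choose $j\in[r]\setminus T$. The embedding that induces $e_T$ is supported near the disks $D_t$ with $t\in T$. Hence $\tau e_T\delta$ is induced by an embedding $\iota\colon A_\emptyset\to A'$ such that $\iota(y)$ meets each of $D_0$ and $x_j$ transversely in one point.

Join these two points by an arc in $\iota(y)$. Form the connected sum $D'=D_0\#x_j$, using as the tube the normal sphere bundle of $\iota(y)$ over this arc. (This is Norman's trick.) Then $D'$ is a $p$-disk which agrees with $D_0$ near its boundary and is disjoint from $\iota(y)$. By an isotopy we shrink $A_\emptyset$ to a neighborhood of $y$ and an arc leading to $W$. By general position we may then assume that $D'$ misses $\iota(A_\emptyset)$.

The normal framings of $D_0$ and $x_j$ give a normal framing of $D'$. The stable framings of the thickened disks $D'$ and $D_0$ differ, relative to the boundary, by an element of $\pi_p(O)$. This element is the obstruction to extending the stable framing of $x_j\times D^q$ over $D^{p+1}\times D^q$. It vanishes by our choice of framing on $S^p\times S^q$.

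Thus the cobordism complementary to $\iota$ ends with the same $\xi$-handle as the one whose attachment defines $s_0$. So $\tau e_T\delta$ factors through the map
$$s_0\colon E(A'\setminus D')\longrightarrow E(A')$$
that attaches this handle. Filling in $\Delta_0$ cancels the handle, and this identifies $A'\setminus D'$ with $W^{p,q}_{r,1}$. The image of $\tau e_T\delta$ therefore lies in the image of $s_0\colon E(W^{p,q}_{r,1})\to E(A')$.

By (\ref{eq:alternating}), the same holds for the isomorphism $\tau e_{[r]}\delta$. Hence this map $s_0$ is surjective. Stabilization identifies it with $s_0\colon E(D^d)\to E(A_\emptyset)$.
\end{proof}

\subsection{Arbitrary Disks}

\begin{proposition}\label{prop:disks}
Let $W$ be admissible and let $Q$ be a $k$-disk with $k\le p-1$. If $k\geq1$, assume that $\partial Q$ meets the base component. Then $\cM_\infty(W\setminus Q)\to\cM_\infty(W)$ is a homology isomorphism.
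\end{proposition}

\begin{proof}
We use downward induction on $k$, for all $W$ at once.

Suppose first that $Q$ is trivial. For $k=p-1$ this is Proposition \ref{prop:trivial}. For smaller $k$, remove the transverse $(k+1)$-disk from $W\setminus Q=W\natural(S^{d-k-1}\times D^{k+1})$. What remains is a copy of $W$, and the composite
$$\cM_\infty(W)\longrightarrow\cM_\infty(W\setminus Q)\longrightarrow\cM_\infty(W)$$
is an equivalence. The first map is a homology isomorphism by induction, and hence so is the second. Every $0$-disk is trivial, since $W$ is connected.

Now let $Q$ be arbitrary and $k\ge1$. Take disjoint parallel copies $Q=Q_1,Q_2,\dots$. By Lemma \ref{lem:cubes}(b) and Corollary \ref{cor:descent},
$$\colim_{S\ne\emptyset}\cM_\infty(W\setminus Q_S)\simeq\cM_\infty(W).$$
If $S\ne\emptyset$ and $j\notin S$, then $Q_j$ is parallel into the base component of $W\setminus Q_S$, so it is a trivial disk there. All maps in the diagram are therefore homology isomorphisms. The indexing poset is directed, so each term maps to the colimit by a homology isomorphism.
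\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:removing}]
The first assertion follows by applying Lemma \ref{lem:cubes}(a) to the handles of $N$ in turn, as $2\le p-1$.

Put $V=W\setminus\operatorname{int}N$. Choose disjoint arcs in $V$ joining the $0$-handles of $N$ to the base component, and let $V'$ be their complement in $V$. By Proposition \ref{prop:disks}, the map $\cM_\infty(V')\to\cM_\infty(V)$ is a homology isomorphism.

We can also obtain $V'$ from $W$ by removing first the $0$-handles, then the arcs, and then the remaining handles. Proposition \ref{prop:disks} applies at every step, so $\cM_\infty(V')\to\cM_\infty(W)$ is a homology isomorphism as well.
\end{proof}

\section{Disjunction for Spaces of Smooth Structures}\label{sec:disjunction}

\subsection{Functors with Disjunction}

\begin{defn}
A functor $F$ from $\Mfd$ to spaces \emph{has disjunction} if the cube $S\mapsto F(W\setminus Q_S)$ is $0$-cartesian for every $W$ and every nonempty finite family of disjoint disks $Q_j\subset W$ of codimension at least $3$.
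\end{defn}

This property passes to finite products, and to the fibres of a map from $F$ to a constant functor. By Theorem \ref{thm:GK}(a), the functor $\Emb^\xi(N,-)$ has disjunction for $N\in\mathcal U$.

\begin{proposition}\label{prop:Kan}
A functor with disjunction is a colimit of functors $\Emb^\xi(N,-)$ with $N\in\mathcal U$.
\end{proposition}

\begin{proof}
Let $F$ have disjunction, and let $F'$ be the left Kan extension of $F|_{\mathcal U}$. Then $F'$ is a colimit of the stated kind, and $F'\to F$ is an equivalence on $\mathcal U$. We show that it is an equivalence on every $W$. We induct on the largest index $i$ in a handle decomposition of $W$, and then on the number of $i$-handles.

Suppose that $i\ge3$. Let $Q_1,Q_2,\dots$ be parallel copies of the cocore of the last $i$-handle. They have codimension $i$. By Corollary \ref{cor:descent}, the map
$$\colim_{S\ne\emptyset}G(W\setminus Q_S)\longrightarrow G(W)$$
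is an equivalence for $G=F$, and for $G=\Emb^\xi(N,-)$ with $N\in\mathcal U$. Since colimits commute, it is also an equivalence for $G=F'$.

For $S\ne\emptyset$, the manifold $W\setminus Q_S$ is obtained from $W$ by replacing the last $i$-handle with $|S|-1$ handles of index $i-1$. So $F'\to F$ is an equivalence on each $W\setminus Q_S$ by induction, and therefore on $W$.
\end{proof}

\subsection{The Structure Functor}
Let $\cS$ be the functor on $\Mfd$ determined by $\cN\to\cN^h$. Thus $\cS(W)$ is the fibre of $\cN(\partial W)\to\cN^h(\partial W)$ over $W$.

\begin{theorem}\label{thm:S}
The functor $\cS$ has disjunction.
\end{theorem}

Let $\widetilde\cN(P)$ be the space classifying block bundles of $\xi$-manifolds with boundary $P$. A block bundle has a stable tangent bundle and a collapse map. So there is a factorization
$$\cN(P)\longrightarrow\widetilde\cN(P)\longrightarrow\cN^h(P),$$
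compatible with gluing cobordisms to $P$. Since $\xi$ is a stable structure, the fibre of the first map over $W$ is the connected space
$$\mathcal D(W)=\widetilde{\Diff}_\partial(W)/\Diff_\partial(W).$$
Let $\cL(W)$ be the fibre of the second map. We treat the two fibres separately, as is done for embeddings in \cite{GK}.

\begin{lemma}\label{lem:D}
Let $W$ be a compact manifold of any dimension at least $6$. For $r\geq1$ disjoint disks $Q_j$ of codimension at least $3$, the cube $S\mapsto\mathcal D(W\setminus Q_S)$ is $1$-cartesian.
\end{lemma}

\begin{proof}
Write $W_S=W\setminus Q_S$, and let $C(-)$ denote the group of concordances. For $r\notin S$, the fibre of $BC(W_{S\cup r})\to BC(W_S)$ is the connected space $\CE(Q_r,W_S)$. By Theorem \ref{thm:GK}(c), the cube $BC(W_\bullet)$ is $1$-cartesian.

The group of block concordances is contractible. Restricting concordances to their top end therefore gives the standard natural fibre sequence \cite{BLR,Ha}
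$$\mathcal D(W_S\times I)\longrightarrow BC(W_S)\longrightarrow\mathcal D(W_S).$$
Taking punctured limits gives a fibre sequence $L'\to L_C\to L$.

We now induct on $r$, for all $W$ at once. A punctured limit is built from the term $S=\emptyset$ by successive pullbacks of the maps $X_T\to\lim_{S\subsetneq T}X_S$, where $\emptyset\ne T\ne[r]$. For $L$ and $L'$ these maps are $1$-connected by induction, because the disks $Q_j\times I$ also have codimension at least $3$. Hence $L$ and $L'$ are connected.

It follows that $\pi_1L_C\to\pi_1L$ is onto. So is $\pi_1BC(W_{[r]})\to\pi_1L_C$. Their composite factors through $\pi_1\mathcal D(W_{[r]})$. Thus $\mathcal D(W_{[r]})\to L$ is a map of connected spaces which is onto on $\pi_1$.
\end{proof}

\begin{lemma}\label{lem:L}
If an embedding $W\subset W'$ in $\Mfd$ induces an equivalence of fundamental groupoids, then $\cL(W)\to\cL(W')$ is an equivalence.
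\end{lemma}

\begin{proof}
We may assume that $W$ is connected, with fundamental group $\pi$. A point of $\cL(W)$ consists of a manifold $X$, a homotopy equivalence $h\colon X\to W$ relative to the boundary covered by a stable bundle map, and a homotopy between the two collapse maps. By transversality, this homotopy amounts to a normal cobordism from $\mathrm{id}_W$ to $h$. The same description applies to block bundles over simplices.

The components of $\cL(W)$ that have the same Whitehead torsion as $h$ therefore form the fibre of the normal invariant map on the simple block structure space of $X$. By the surgery fibration (\cite{Qu}, \cite[Chapters 10 and 17A]{Wa}), its $k$-th homotopy group is $L^s_{d+k+1}(\Z[\pi])$ for $k\ge0$, naturally for codimension zero embeddings. Hence $\cL(W)\to\cL(W')$ is an equivalence onto a union of components.

It remains to see that every component is hit. Let $V'$ be a normal cobordism from $\mathrm{id}_{W'}$ to a homotopy equivalence $X'\to W'$. By Wall's realization theorem, its obstruction in $L^h_{d+1}(\Z[\pi])$ is also that of a normal cobordism $V$ from $\mathrm{id}_W$ to some homotopy equivalence $X\to W$. Extend $V$ by a product over $W'\setminus W$, and glue its reverse to $V'$. The union has zero obstruction, so surgery turns it into an $h$-cobordism from $X\cup(W'\setminus W)$ to $X'$. By the classification of $h$-cobordisms, this is extended from an $h$-cobordism on $X$. Appending the latter to $V$ gives a preimage of the component of $V'$.
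\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:S}]
Removing disks of codimension at least $3$ does not change the fundamental groupoid. By Lemma \ref{lem:L}, the cube $\cL(W\setminus Q_\bullet)$ is constant. It thus suffices to examine the fibres of $\cS(W\setminus Q_\bullet)\to\cL(W\setminus Q_\bullet)$.

A point of $\cL(W\setminus Q_{[r]})$ has an underlying manifold $X$. Gluing the neighborhoods of the $Q_j$ back on to $X$ gives a manifold $X'$ with $X'\setminus Q_{[r]}=X$. The cube of fibres over this point is $\mathcal D(X'\setminus Q_\bullet)$, which is $1$-cartesian by Lemma \ref{lem:D}.
\end{proof}

\section{The \v{C}ech Resolution}\label{sec:resolution}

\subsection{Twisted Coefficients}
Put $P=\partial M$. Let $\cN_\infty$ be the colimit, under stabilization, of the space of admissible manifolds in $\cN(P)$. Define $\cN^h_\infty$ similarly; admissibility is a homotopy invariant condition. The spaces $\cM_\infty(M)$ and $\cH_\infty(M)$ are components of these two spaces.

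For a functor $F$ on $\Mfd$, let $\cN_\infty(F)$ be the corresponding colimit of the spaces of pairs $(W,x)$, with $W$ admissible and $x\in F(W)$. There are natural maps
$$\cN_\infty\longleftarrow\cN_\infty(F)\longrightarrow\Phi(F).$$

\begin{proposition}\label{prop:twisted}
If $F$ has disjunction, then each fibre of $\cN_\infty(F)\to\Phi(F)$ maps to $\cN_\infty$ by a homology isomorphism.
\end{proposition}

\begin{proof}
For $b\in\Phi(F)$, let $F_b(W)$ be the fibre of $F(W)\to\Phi(F)$ over $b$. Colimits of spaces commute with base change. So $\Phi(F_b)\simeq *$, and the fibre in question is $\cN_\infty(F_b)$.

The functor $F_b$ has disjunction. By Proposition \ref{prop:Kan} we can write
$$F_b\simeq\colim_{\alpha\in\mathcal A}\Emb^\xi(N_\alpha,-),\qquad N_\alpha\in\mathcal U.$$
Applying $\Phi$ shows that $B\mathcal A\simeq *$. Theorem \ref{thm:removing}, applied to each component, says that $\cN_\infty(\Emb^\xi(N_\alpha,-))\to\cN_\infty$ is a homology isomorphism. The construction $\cN_\infty(-)$ preserves colimits. Hence $\cN_\infty(F_b)\to B\mathcal A\times\cN_\infty\simeq\cN_\infty$ is a homology isomorphism.
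\end{proof}

\subsection{The Main Theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Y_k=\cN\times_{\cN^h}\cdots\times_{\cN^h}\cN$, with $k+1$ factors. These form a simplicial object in functors on $\cC$. Its realization is $\cN^h$, because $\cN\to\cN^h$ is surjective on components by definition.

Put $\bK_k=\colim_\cC Y_k$, and let $Y^\infty_k$ be the stabilization of the admissible part of $Y_k(P)$. We have a map of simplicial spaces
$$Y^\infty_\bullet\longrightarrow\bK_\bullet.$$
Its realization is $\cN^h_\infty\to\bK$, and in degree zero it is $\cN_\infty\to *$.

Projection to any one of the $k+1$ factors is a map $Y_k\to\cN$ whose functor of fibres is $\cS^k$. It identifies $Y_k^\infty\to\bK_k$ with $\cN_\infty(\cS^k)\to\Phi(\cS^k)$. The functor $\cS^k$ has disjunction by Theorem \ref{thm:S}. By Proposition \ref{prop:twisted}, each vertex map $Y_k^\infty\to Y^\infty_0$ therefore restricts to a homology isomorphism on every fibre over $\bK_k$. A simplicial operator followed by a vertex map is again a vertex map. So all simplicial operators induce homology isomorphisms on fibres.

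We conclude by the homology fibration argument of \cite{MS}, in the following form. The singular chains of the fibres are local systems $\mathcal E_k$ of chain complexes on the spaces $\bK_k$. We have just shown that they are compatible under pullback. Hence $\mathcal E_k\simeq u_k^*\mathcal E$ for a local system $\mathcal E$ on $\bK$, where $u_k\colon\bK_k\to\bK$ is the canonical map. The chains of the fibres of $\cN^h_\infty\to\bK$ form the local system
$$\colim_k\,(u_k)_!\,\mathcal E_k\simeq\colim_k\,(u_k)_!\,u_k^*\mathcal E\simeq\mathcal E,$$
where $(u_k)_!$ is left adjoint to $u_k^*$. Its value at the base point is $\mathcal E_0=C_*(\cN_\infty)$.

Thus $\cN_\infty$ maps to the fibre of $\cN^h_\infty\to\bK$ by a homology isomorphism. In particular this map is a bijection on components. The theorem now follows from Proposition \ref{prop:B}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:invariance}]
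Let $M$ and $M'$ have the same normal homotopy type. Then $\cM_\infty(M)$ and $\cM_\infty(M')$ have the homology of two components of the fibre of $\cH_\infty(M)\to\bK$. The total space is connected, so monodromy permutes these components transitively, by homotopy equivalences. An $h$-cobordism or a Wall realization gives a point of $\cL(M)$, and hence a manifold of the same normal homotopy type.
\end{proof}

\section{Graph Classes}\label{sec:graphs}

In this section we prove Theorem \ref{thm:graphs}. Homology has rational coefficients, and $B$ is contractible, so that $\xi$-structures are stable framings. We find classes of homotopy automorphisms that die when the products $S^i\times S^{d-i}$ with $p<i<q$ are added. Such classes vanish in $\Omega B\cC^h$, and Theorem \ref{thm:main} will lift them to smooth bundles.

\subsection{The Lie Models}
Let $J$ be either $J_0=\{p,q\}$ or $J_1=\{p,p+1,\dots,q\}$. Let $W_g^J$ be the boundary connected sum of the manifolds $W^{i,d-i}_{g,1}$ for $i\in J$ with $i\le d/2$. Put
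$$A^J_g=\BhAut_\partial(W^J_g),\qquad A^J=\colim_gA^J_g,\qquad \cH^J=\colim_g\cH(W^J_g).$$
Boundary connected sum is homotopy commutative. By the group completion theorem \cite{MS,RW}, the plus constructions of $A^J$ and $\cH^J$ are therefore loop spaces. Their rational homotopy groups are the primitives in homology.

Let $\Gamma_g^J$ be the image of $\pi_1A^J_g$ in the automorphisms of $H=\widetilde H_*(W^J_g)$. It is an arithmetic subgroup of a product of copies of $GL_g$, with one factor $O_{g,g}$ or $Sp_{2g}$ if $d/2\in J$. The derivations of the free Lie algebra on $s^{-1}H$ that annihilate the boundary class form the graded Lie algebra
$$s^{2-d}\bigoplus_{a\ge2}\mathrm{Lie}(\!(a)\!)\otimes_{\Sigma_a}(s^{-1}H)^{\otimes a}.$$
Let $\mathfrak g_g$ be the subalgebra spanned by the elements of positive degree, and those of degree zero with $a\ge3$.

\begin{theorem}[Berglund--Madsen, Berglund--Zeman, Berglund--Stoll, \cite{BM,BZ,BS}]\label{thm:model}
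The cover $T_g$ of $A^J_g$ with deck group $\Gamma^J_g$ has cohomology $H^*_{CE}(\mathfrak g_g)$, equivariantly. There are isomorphisms
$$H^*(A^J_g)\cong H^*(\Gamma^J_g;H^*_{CE}(\mathfrak g_g)),$$
compatible with stabilization, in which the summand $H^*(\Gamma^J_g;H^0_{CE})$ is pulled back from $B\Gamma^J_g$.
\end{theorem}

We also use Borel's theorem \cite{Bo}. Let $V$ be a subquotient of a sum of tensor powers $H^{\otimes t}$ with $t$ bounded, and let $\Gamma'\subset\Gamma^J_g$ have finite index. Then $H^*(\Gamma';V)\cong H^*(\Gamma^J_\infty)\otimes V^{\Gamma^J_g}$ in a range of degrees that tends to infinity with $g$ and does not depend on $\Gamma'$.

\begin{lemma}\label{lem:cover}
The map $\cH^J\to A^J$ is a rational homology isomorphism.
\end{lemma}

\begin{proof}
The fibre of $\cH(W_g^J)\to A_g^J$ is a union of components of $\Omega^{\infty+d}\Sigma^\infty(W^J_g)_+$. Since $W_g^J$ is homotopy equivalent to a wedge of spheres of dimensions below $d$, all homotopy groups of this space, including $\pi_0$, are finite. So $\cH(W_g^J)$ has the rational homology of a finite cover of $A_g^J$.

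The space $T_g$ classifies the automorphisms acting trivially on integral homology. These act nilpotently on $\pi_*(W_g^J)$, and the corresponding classifying space of pointed automorphisms is nilpotent \cite{DZ}. Fixing the boundary sphere is a fibration with fibre in $\Omega^{d-1}W^J_g$, so $T_g$ is nilpotent too. Its connected finite covers therefore have the same rational cohomology as $T_g$.

A connected finite cover of $A^J_g$ fibres over some $B\Gamma'$, with such a cover of $T_g$ as fibre. Comparing Serre spectral sequences by Borel's theorem proves the lemma.
\end{proof}

By classical invariant theory, the stable coinvariants of the Chevalley--Eilenberg chains of $\mathfrak g_g$ are spanned by graphs; see \cite{Ko,BM} for the orthogonal and symplectic factors, and \cite[Section 3]{St} for the general linear ones. A vertex is a factor of $\mathfrak g_g$, and an edge pairs $H_i$ with $H_{d-i}$.

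The connected part $\fG^J$ is described as follows. We take graphs as in $\fG_d$, with the same degrees and signs, but we allow bivalent vertices. Each half-edge $h$ carries a weight $w_h\in J$, and the two weights on an edge add up to $d$. At every vertex $v$ we require
\begin{equation}\label{eq:vertex}
\sum_{h\text{ at }v}(w_h-1)\ge d-2,
\end{equation}
with strict inequality if $v$ is bivalent. This complex is finite dimensional in each degree.

Theorem \ref{thm:model} and Borel's theorem give $H_*(A^J)\cong H_*(\Gamma^J_\infty)\otimes\mathrm{Sym}(H_*\fG^J)$. Let $P^J_k$ be the space of primitives in $H_k(A^J)$ that vanish in $H_k(\Gamma^J_\infty)$. Both homologies are free graded commutative algebras on their primitives, and the first surjects onto the second. Hence
\begin{equation}\label{eq:dimension}
\dim P^J_k=\dim H_k(\fG^J).
\end{equation}

\subsection{The Graph Complexes}
Let $\mathcal G_r$ be the category of connected graphs of rank $r\ge2$ with valences at least $3$, whose morphisms are generated by isomorphisms and forest collapses. For a functor $\mathcal F$ from the categories $\mathcal G_r$ to rational chain complexes, let $\fG_d[\mathcal F]$ be the complex in which each graph $G$ of $\fG_d$ also carries an element of $\mathcal F(G)$. This construction is exact and preserves quasi-isomorphisms.

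We express $\fG^J$ in this form by erasing bivalent vertices, as in \cite[Section 4]{St}. Follow a string of bivalent vertices from a vertex $u$ to a vertex $v$, and record the initial weight of each edge. By (\ref{eq:vertex}) these weights increase strictly. In particular no graph is a circle. The weights form a face $F$ of the simplex $\Delta^J$ with vertex set $J$. The weight at $u$ is $\min F$ and the weight at $v$ is $d-\max F$. Collapsing the edges of the string is the simplicial boundary. Reversing the string is a chain map that acts on vertices by $i\mapsto d-i$ and permutes faces up to sign, so it is the simplicial involution.

For $G\in\mathcal G_r$ with edge set $E$, let $X^J_G\subset(\Delta^J)^E$ be the subcomplex of cells $\prod_eF_e$ that satisfy (\ref{eq:vertex}) at all vertices of $G$. Collapsing an edge acts by forgetting its coordinate. We have shown that
$$\fG^J=\fG_d[C_*(X^J)].$$

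\begin{lemma}\label{lem:J1}
Each $X_G^{J_1}$ is acyclic. Hence $H_*(\fG^{J_1})\cong H_*(\fG_d)$.
\end{lemma}

\begin{proof}
Let $e$ join distinct vertices $u$ and $v$, and fix an open cell of $X^{J_1}_{G/e}$. Let $t_u$ and $t_v$ be the sums of $w_h-1$ over the other half-edges at $u$ and $v$. The fibre of $X^{J_1}_G\to X^{J_1}_{G/e}$ over this cell is the simplex on
$$\{\,i\;:\;p\le i\le q,\quad d-1-t_u\le i\le t_v+1\,\}.$$
This set is nonempty, because $t_u+t_v\ge d-2$ and $t_u,t_v\ge p-1$. So the projection is a homology isomorphism. By collapsing a maximal tree we may assume that $G$ has one vertex.

Condition (\ref{eq:vertex}) now says that the widths $\max F_e-\min F_e$ have sum at most $(r-1)(d-2)$. Filter the cellular chains by this sum. The faces with given minimum $a$ and maximum $b$ span an acyclic subquotient when $b-a\ge2$. So $X^{J_1}_G$ has the homology of its subcomplex on which all widths are at most $1$. Since $r\le(r-1)(d-2)$, this subcomplex is the whole cube $[p,q]^r$.
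\end{proof}

\begin{lemma}\label{lem:J0}
There are short exact sequences
$$0\longrightarrow H_k(\fG^{\le m}_{d+1})\longrightarrow H_k(\fG^{J_0})\longrightarrow H_k(\fG_d)\longrightarrow0.$$
\end{lemma}

\begin{proof}
Identify $(\Delta^{J_0})^E$ with the cube $I_G=[-1,1]^E\subset C^1(G;\R)$, so that an oriented edge has value $1$ when its head has weight $q$. For a set $A$ of vertices, let $X(G,A)\subset I_G$ be the subcomplex on which each vertex in $A$ is the head of an edge of value $1$. Condition (\ref{eq:vertex}) fails exactly at vertices of valence at most $m$ all of whose weights are $p$. Thus $X^{J_0}_G=X(G,A)$, where $A$ is the set of vertices of valence at most $m$.

When we collapse an edge, put the new vertex in $A$ if and only if both ends were in $A$. The projection $X(G,A)\to X(G/e,A)$ is then onto, and its fibres are points or intervals. Collapsing a maximal tree shows that $X(G,A)$ is contractible unless $A$ contains all vertices. In that case we write $Z_G=X(G,A)$, and $Z_G\simeq\partial[-1,1]^r$. The functor $Z$ inverts all morphisms, so it defines a spherical fibration over $B\mathcal G_r$.

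We claim that this is the sphere bundle of the flat vector bundle $H^1(G;\R)$. Given $x\in Z_G$, follow edges of value $1$ backwards until a vertex repeats. This gives a cycle $c$ all of whose edges have value $1$. No forest contains $c$, so the image of $x$ under any forest collapse is still positive on $c$. Convex combinations of these images are therefore nonzero in $H^1(G;\R)$. They define a map from $\colim Z$ to the complement of the zero section. This map is an equivalence over a graph with one vertex, which proves the claim.

The structure group of the flat bundle is $GL_r(\Z)$. Sullivan \cite{Su} proved that flat $SL_r(\Z)$-bundles have zero rational Euler class. By transfer from the orientation cover, the twisted Euler class of our bundle vanishes too. Hence $C_*(Z)\to C_*(I)\simeq\Q$ has a section in the derived category of functors on $\mathcal G_r$. Since $Z\subset X^{J_0}\subset I$, the map
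$$H_*(\fG^{J_0})\longrightarrow H_*(\fG_d[C_*(I)])=H_*(\fG_d)$$
is onto.

Its cofibre is $\fG_d[C_*(I,X^{J_0})]$. The homology of $(I_G,X^{J_0}_G)$ is $\det H^1(G)$ in degree $r$ if all valences of $G$ are at most $m$, and is zero otherwise. Twisting $\fG_d$ by $\det H^1(G)$ in degree $r-1$ gives $\fG_{d+1}$. So the cofibre is the suspension of $\fG^{\le m}_{d+1}$, and the long exact sequence breaks up as stated.
\end{proof}

\subsection{Lifting to Smooth Bundles}

\begin{proof}[Proof of Theorem \ref{thm:graphs}]
Adding the intermediate products of spheres maps $P_k^{J_0}$ to $P_k^{J_1}$. Let $R_k$ be the kernel. By (\ref{eq:dimension}) and Lemmas \ref{lem:J1} and \ref{lem:J0},
$$\dim R_k\ge\dim H_k(\fG^{J_0})-\dim H_k(\fG_d)=\dim H_k(\fG^{\le m}_{d+1}).$$
We show that every $z\in R_k$ comes from a smooth bundle.

Note that $\cH^{J_0}=\cH_\infty(D^d)$. By Lemma \ref{lem:cover} we may regard $z$ as an element of $\pi_k(\cH_\infty(D^d)^+)\otimes\Q$ whose Hurewicz image dies in $H_k(\cH^{J_1})$. That is, it dies after a cobordism is glued on. Gluing a cobordism acts on $\Omega B\cC^h$ by an equivalence, so $z$ maps to zero in $H_k(\Omega B\cC^h)$. The map to the loop space $\Omega B\cC^h$ extends over the plus construction, and the rational Hurewicz map of a loop space is injective. So $z$ maps to zero in $\pi_k(\Omega B\cC^h)\otimes\Q$.

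It follows that $z$ lifts to the rational homotopy, and hence the rational homology, of the base component of
$$\cH_\infty(D^d)^+\times_{\Omega B\cC^h}\Omega^\infty\MT.$$
Acyclic maps are stable under base change, so the plus construction does not affect the homology of this pullback. By Theorem \ref{thm:main}, the class $z$ comes from $H_k(\cM_\infty(D^d))$. Forgetting the stable framing gives the required class in $\colim_gH_k(\BDiff_\partial(W^{p,q}_{g,1}))$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} C. Barwick, \emph{Spectral Mackey functors and equivariant algebraic $K$-theory (I)}, Adv. Math. 304 (2017).

\bibitem{BM} A. Berglund and I. Madsen, \emph{Rational homotopy theory of automorphisms of manifolds}, Acta Math. 224 (2020).

\bibitem{BS} A. Berglund and R. Stoll, \emph{Equivariant algebraic models for relative self-equivalences and block diffeomorphisms}, arXiv preprint (2025).

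\bibitem{BZ} A. Berglund and T. Zeman, \emph{Algebraic models for classifying spaces of fibrations}, arXiv preprint (2022).

\bibitem{Bol} B. Bollob\'as, \emph{The asymptotic number of unlabelled regular graphs}, J. London Math. Soc. 26 (1982).

\bibitem{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 7 (1974); Part II in \emph{Manifolds and Lie groups}, Progr. Math. 14 (1981).

\bibitem{BP} B. Botvinnik and N. Perlmutter, \emph{Stable moduli spaces of high-dimensional handlebodies}, J. Topol. 10 (2017).

\bibitem{BLR} D. Burghelea, R. Lashof and M. Rothenberg, \emph{Groups of automorphisms of manifolds}, Lecture Notes in Math. 473 (1975).

\bibitem{Dj} A. Djament, \emph{Sur l'homologie des groupes unitaires \`a coefficients polynomiaux}, J. K-Theory 10 (2012).

\bibitem{DV} A. Djament and C. Vespa, \emph{Sur l'homologie des groupes orthogonaux et symplectiques \`a coefficients tordus}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

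\bibitem{DZ} E. Dror and A. Zabrodsky, \emph{Unipotency and nilpotency in homotopy equivalences}, Topology 18 (1979).

\bibitem{Eb} J. Ebert, \emph{A vanishing theorem for characteristic classes of odd-dimensional manifold bundles}, J. Reine Angew. Math. 684 (2013).

\bibitem{ER} J. Ebert and J. Reinhold, \emph{Some rational homology computations for diffeomorphisms of odd-dimensional manifolds}, arXiv:2203.03414.

\bibitem{GMTW} S. Galatius, I. Madsen, U. Tillmann and M. Weiss, \emph{The homotopy type of the cobordism category}, Acta Math. 202 (2009).

\bibitem{GRW14} S. Galatius and O. Randal-Williams, \emph{Stable moduli spaces of high-dimensional manifolds}, Acta Math. 212 (2014).

\bibitem{GRW18} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. I}, J. Amer. Math. Soc. 31 (2018).

\bibitem{GRW17} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. II}, Ann. of Math. 186 (2017).

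\bibitem{Go90} T. Goodwillie, \emph{A multiple disjunction lemma for smooth concordance embeddings}, Mem. Amer. Math. Soc. 86 (1990).

\bibitem{Go92} T. Goodwillie, \emph{Calculus II: Analytic functors}, K-Theory 5 (1992).

\bibitem{GK} T. Goodwillie and J. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. 8 (2015).

\bibitem{GKK} T. Goodwillie, M. Krannich and A. Kupers, \emph{Stability of concordance embeddings}, arXiv:2207.13216.

\bibitem{Ha} A. Hatcher, \emph{Concordance spaces, higher simple-homotopy theory, and applications}, Proc. Sympos. Pure Math. 32 (1978).

\bibitem{HP} F. Hebestreit and N. Perlmutter, \emph{Cobordism categories and moduli spaces of odd dimensional manifolds}, Adv. Math. 353 (2019).

\bibitem{Ko} M. Kontsevich, \emph{Formal (non)commutative symplectic geometry}, The Gelfand Mathematical Seminars 1990--1992, Birkh\"auser (1993).

\bibitem{LV} A. Lazarev and A. Voronov, \emph{Graph homology: Koszul and Verdier duality}, Adv. Math. 218 (2008).

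\bibitem{LF} J. Lobo Fernandes, \emph{Stable moduli spaces of odd-dimensional manifold triads}, arXiv:2510.17986.

\bibitem{MS} D. McDuff and G. Segal, \emph{Homology fibrations and the ``group-completion'' theorem}, Invent. Math. 31 (1976).

\bibitem{Pe13} N. Perlmutter, \emph{Homological stability for moduli spaces of odd dimensional manifolds}, arXiv:1311.5648.

\bibitem{Pe14} N. Perlmutter, \emph{Homological stability for the moduli spaces of products of spheres}, arXiv:1408.1903.

\bibitem{Pi} A. Picot, \emph{The homotopy type of the Poincar\'e cobordism category for surfaces}, arXiv:2510.07659.

\bibitem{Qu} F. Quinn, \emph{A geometric formulation of surgery}, in \emph{Topology of Manifolds}, Markham (1970).

\bibitem{RW} O. Randal-Williams, \emph{`Group-completion', local coefficient systems and perfection}, Q. J. Math. 64 (2013).

\bibitem{St} R. Stoll, \emph{The stable cohomology of self-equivalences of connected sums of products of spheres}, arXiv:2203.15650.

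\bibitem{Su} D. Sullivan, \emph{La classe d'Euler r\'eelle d'un fibr\'e vectoriel \`a groupe structural $SL_n(\Z)$ est nulle}, C. R. Acad. Sci. Paris 281 (1975).

\bibitem{Wa} C. T. C. Wall, \emph{Surgery on compact manifolds}, second edition, Amer. Math. Soc. (1999).

\bibitem{WW} M. Weiss and B. Williams, \emph{Automorphisms of manifolds}, arXiv:math/0012101.

\end{thebibliography}

\end{document}
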